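\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rm}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\En}{\operatorname{En}}
\newcommand{\uin}{u_{\rm in}}

\begin{document}
\title{Global Existence and Scattering of Non-radial Solutions to 3D Semi-linear Wave Equation with Critical Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing equation $\partial_t^2u-\Delta u=-|u|^{p-1}u$ in three space dimensions for $43/13<p<5$, a range which contains $[10/3,5)$. We prove that all initial data in the critical Sobolev space $\dot H^{s_p}\times\dot H^{s_p-1}$ give global solutions. If the data also belong to $\dot H^{1/2}\times\dot H^{-1/2}$, then the solution scatters. We assume no symmetry, no spatial weight and no a priori bound, and the energy may be infinite. The proof combines a smoothing estimate governed by the energy flux through light cones with an interaction Morawetz estimate, which is iterated over scales and Lorentz frames.
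\end{abstract}

\section{Introduction}

\subsection{Background}

Let $3<p<5$, $F(u)=|u|^{p-1}u$ and $\Box=\partial_t^2-\Delta$. This paper concerns real-valued solutions of
\[
 \Box u+F(u)=0\quad\hbox{in }\Rm\times\Rm^3,\qquad u[0]:=(u,u_t)|_{t=0}=(u_0,u_1).\qquad (CP1)
\]

\paragraph{Critical Sobolev spaces} Write $\cH^\sigma=\dot H^\sigma\times\dot H^{\sigma-1}(\Rm^3)$. The symmetry $u\mapsto N^{-2/(p-1)}u(t/N,x/N)$ preserves the norm of $\cH^{s_p}$, where $s_p=\frac32-\frac2{p-1}$. The problem is locally well-posed in this space \cite{LS}. Since $s_p<1$, the conserved energy
\[
 E=\int_{\Rm^3}\Big(\frac12|u_t|^2+\frac12|\nabla u|^2+\frac{|u|^{p+1}}{p+1}\Big)dx
\]
is infinite for general critical data.

\paragraph{Global behaviour} For $p=5$ the energy is critical and solutions are global \cite{Gr}. For smaller powers the central question is the following; see \cite[Conjecture 1.1]{Shen}.

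\begin{conjecture}\label{conj}
Every solution of (CP1) with data in $\cH^{s_p}$ is global and scatters.
\end{conjecture}

\paragraph{Radial initial data} Dodson \cite{D1,D2} proved the conjecture for radial data and $3\le p<5$. His argument relies on radial Strichartz estimates.

\paragraph{Non-radial initial data} Earlier results without symmetry need further hypotheses.
\begin{itemize}
\item Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved scattering for solutions which are assumed to stay bounded in $\cH^{s_p}$.
\item Finite-energy solutions scatter if the energy density decays at infinity. The conformal conservation law \cite{St,GV1} uses the weight $|x|^2$. Yang \cite{Y1} lowered the exponent to any number above $1$, and the inward/outward energy theory of Shen \cite{Shen} lowered it to any number above $(5-p)/2$.
\item Dodson \cite{D3} treated data in a critical Besov space based on $L^1$, whose free evolution has pointwise decay.
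\item Fourier truncation and the I-method give global existence for some regularities strictly between $s_p$ and $1$; see \cite{KPV,ShenI}.
\end{itemize}

\subsection{Motivation and Idea}

As in the I-method \cite{CKSTT1}, we control the energy of the low frequency part of $u$. At critical regularity the error must be bounded independently of the length of the time interval.

\paragraph{Energy flux as a weight} The energy bounds the integral of $|u|^{p+1}$ over every light cone. We show that a potential whose square is integrable on all light cones is a small perturbation of $\Box$ at high frequency, globally in time. This is a variant of the uniform Sobolev and weighted $L^2$ estimates of \cite{KRS,RV,KS}.

\paragraph{Low frequencies} Because $F$ has limited smoothness, very low frequencies can feed high ones directly. We bound this effect by a recursion in frequency. Recursions of this kind go back to Dodson's long-time Strichartz estimates \cite{D4}, and Su and Zhao \cite{SZ} recently used one for the non-radial cubic Schr\"odinger equation. Our recursion closes if the low frequency part lies in $L^b_{t,x}$ for some $b<p+1+\frac{13}2(p-3)$.

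\paragraph{Interaction Morawetz estimate} We obtain such a bound for $b>p+3$, and this explains the restriction $p>43/13$. After mollification the energy-momentum tensor is positive semi-definite up to a small error. An interaction Morawetz estimate then controls the invariant mass of the solution in smaller cubes. We pass to the rest frame of each cube and repeat. The interaction method is due to \cite{CKSTT2} and was used for wave equations in \cite{D5}. For estimates on positive tensors see Serre \cite{Se}. Induction on scales with Lorentz rescaling is familiar from restriction theory \cite{W}.

\paragraph{Scattering} We run the frequency argument again in hyperbolic coordinates \cite{Ta,ShenH,D1}, where the conserved energy is replaced by a decreasing one.

\subsection{Main Results}

\begin{theorem}\label{main1}
Let $43/13<p<5$. For every $(u_0,u_1)\in\cH^{s_p}$ the solution of (CP1) exists for all time. It satisfies $u[\cdot]\in C(\Rm;\cH^{s_p})$ and $u\in L^{2(p-1)}([-T,T]\times\Rm^3)$ for every $T$.
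\end{theorem}

\begin{theorem}\label{main2}
Let $43/13<p<5$ and $(u_0,u_1)\in\cH^{s_p}\cap\cH^{1/2}$. Then $u\in L^{2(p-1)}(\Rm\times\Rm^3)$, and there are free waves $U^\pm$ such that
\[
 \lim_{t\to\pm\infty}\|u[t]-U^\pm[t]\|_{\cH^\sigma}=0
\]
for every $\sigma\in[1/2,1]$ with $(u_0,u_1)\in\cH^\sigma$. In particular, all data in $H^1\times(L^2\cap\dot H^{-1/2})$ scatter in the energy space.
\end{theorem}

\begin{remark}
These theorems do not settle Conjecture \ref{conj} completely. We do not treat $p\le43/13$, and we do not remove the low frequency condition $\cH^{1/2}$ from the scattering statement. That condition is invariant under translations and imposes no rate of spatial decay. It neither implies nor follows from the weighted condition of \cite{Shen}.
\end{remark}

\subsection{The Structure of This Paper}

Section 2 contains the local theory and the linear estimates. Section 3 proves the space-time bound, for all $3<p<5$. Section 4 carries out the recursion in frequency. Section 5 proves the two theorems.

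\section{Preliminary Results}

\paragraph{Notation} Put $s=s_p$, $r=2(p-1)$ and $\nu=2(1-s)\in(0,1)$. The norm $\|\cdot\|_q$ is taken over space-time, and $\partial=(\partial_t,\nabla)$. The letters $K,M,N$ denote powers of $2$. From Section 4 on we fix
\[
 \max\Big\{2,\frac2{p-3}\Big\}<\beta<\frac{13}2,\qquad b=p+1+\beta(p-3)>p+3 .
\]
This is possible exactly when $p>43/13$. Constants in $\lesssim$ never depend on $\eps$, $N$ or the solution, unless we say so.

\subsection{Strichartz Estimates and Local Theory}

Let $\frac12\le\sigma\le1$, $2<q\le\infty$, $2\le\tilde q<\infty$, $\frac1q+\frac1{\tilde q}\le\frac12$ and $\frac1q+\frac3{\tilde q}=\frac32-\sigma$. Then \cite{GV2}
\begin{equation}\label{str}
 \|U\|_{L^qL^{\tilde q}}+\sup_t\|U[t]\|_{\cH^\sigma}\lesssim\|U[0]\|_{\cH^\sigma}+\|\Box U\|_{L^{2/(1+\sigma)}L^{2/(2-\sigma)}} .
\end{equation}
We use the following standard facts; see \cite{LS} and \cite[Section 2]{Shen}.
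\begin{itemize}
\item Solutions depend continuously on their data in $\cH^s$, on compact subintervals of the lifespan.
\item If $\|u\|_r$ is finite on $[0,T_+)$, then $T_+=\infty$ and $u$ scatters. It does so in each $\cH^\sigma$, $\frac12\le\sigma\le1$, which contains the data, because $\||D|^{\sigma-1/2}F(u)\|_{4/3}\lesssim\|u\|_r^{p-1}\||D|^{\sigma-1/2}u\|_4$.
\item Small data in $\cH^s$ give $\|u\|_r\lesssim\|u[0]\|_{\cH^s}$ and $\|u\|_4\lesssim\|u[0]\|_{\cH^{1/2}}$.
\item The equation $\Box v+F(v)=f\in L^1_{\rm loc}L^2$ is globally well-posed in $H^1\times L^2$. If the data and $f$ are in $C_c^\infty$, then $v\in C^2$.
\end{itemize}

We call a solution of (CP1) \emph{regular} if its data are in $C_c^\infty$. By \cite[Theorem 1.1]{Y2}, a regular solution satisfies $|u|\le C_u\langle t\rangle^{-1}$. Together with the support property and the energy, this gives
\[
 F(u)\in L^1L^2\cap L^{4/3},\qquad \partial F(u)\in L^{4/3},\qquad u\in L^4\cap L^\infty .
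\]
These bounds are used only qualitatively.

\subsection{Two Settings and Frequency Cut-offs}

We work on $\Rm\times\Sigma$ with $\Box=\partial_t^2+\mathcal L$ in two settings.
\begin{itemize}
\item[(E)] $\Sigma=\Rm^3$, $\mathcal L=-\Delta$, $\mathfrak s(d)=d$ and $Z=\partial$. Translations and convolutions act in all four variables.
\item[(H)] $\Sigma=\mathbb H^3$, $\mathcal L=-\Delta_{\mathbb H^3}-1\ge0$, $\mathfrak s(d)=\sinh d$ and $Z=\partial_t$. Translations and convolutions act in $t$ only.
\end{itemize}
A free wave has energy $\En(U)=\|U_t\|_{L^2}^2+\|\mathcal L^{1/2}U\|_{L^2}^2$. The retarded inverse of $\Box$ is
\[
 Gh(t,x)=\int_\Sigma\frac{h(t-d,x')}{4\pi\mathfrak s(d)}\,dx',\qquad d=\operatorname{dist}(x,x').
\]
The coordinates $(t,x)=e^\tau(\cosh\rho,\omega\sinh\rho)$ identify the cone $\{t>|x|\}$ with $\Rm_\tau\times\mathbb H^3$. Multiplying solutions by $e^\tau$ and sources by $e^{3\tau}$ turns (E) into (H). This preserves the $L^4$ norms of solutions and the $L^{4/3}$ norms of sources. Hence $\|Gh\|_4\lesssim\|h\|_{4/3}$ in both settings.

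\paragraph{Cut-offs} Let $\lambda$ be the variable dual to $t$.

In (E), fix an even $\chi_0\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$. Let $S_K^x$ and $S^t_K$ have symbols $\chi_0(|\xi|/K)$ and $\chi_0(\lambda/4K)$, and put $S_K=S_K^tS_K^x$. We measure frequency by $\max(|\lambda|/4,|\xi|)$. Thus $S_K$ equals $1$ up to frequency $K$ and vanishes beyond $2K$.

In (H), fix an even $\varphi\in C_c^\infty(\Rm)$ with $\hat\varphi=1+O(\lambda^8)$. For $K\ge1$ let $S_K$ have symbol $\prod_{j\ge0}\hat\varphi(2^{-j}\lambda/K)$.

Put $\Delta_K=S_K-S_{K/2}$, with $K\ge2$ in (H).

An operator \emph{of scale $K$} is convolution with the $L^1$-normalized dilate $\theta_K$ of a function $\theta$ from a fixed bounded set. In (E) we require $\hat\theta\in C_c^\infty(\Rm^4)$, and in (H) we require $\theta\in C_c^\infty(\Rm)$. The operator is \emph{cancellative} if $\hat\theta$ vanishes in a fixed neighbourhood of $0$ in (E), or at $0$ in (H).

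For $K\le N$ we have $S_K=\Theta S_{2N}$ with $\Theta$ of scale $K$. In (H) this holds because all partial products of the factors $\hat\varphi(2^{-j}\lambda)$, $j\ge1$, obey one polynomial bound. Similarly $\Delta_K=\Theta S_{2N}$ with $\Theta$ cancellative. For $j\le6$ we may also write
\begin{equation}\label{moments}
 \Delta_K=K^{-j}\sum_{|\alpha|=j}\Theta_\alpha Z^\alpha,\qquad 1-S_K=K^{-j}\sum_{|\alpha|=j}Q_\alpha Z^\alpha .
\end{equation}
Here the $\Theta_\alpha$ are cancellative, and the $Q_\alpha$ are convolutions with measures of bounded mass. In (H) these measures are supported in $|t|\lesssim1/K$.

\subsection{Linear Estimates with Flux Weights}

Define
\[
 [g]^4=\sup_{t,x,\pm}\int_\Sigma|g(t\pm d,x')|^4dx',\qquad
 \|\phi\|_\cK=\sup_{[g]\le1}\|g\phi\|_2,\qquad
 \|\phi\|_{X_K}=K^{1/4}\|\phi\|_\cK+\|\phi\|_4 .
\]
For $X=\cK$ or $X_K$ let $\|h\|_{X'}=\sup\{\iint|h\phi|:\|\phi\|_X\le1\}$. All these norms are translation invariant and monotone in the modulus of the function. Directly from the definitions,
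\begin{gather}
 \|gk\|_{\cK'}\le[g]\,\|k\|_2,\qquad \|h\|_{X_K'}\le\min\{K^{-1/4}\|h\|_{\cK'},\|h\|_{4/3}\},\nonumber\\
 \|h\|_{X_M'}\le\|h\|_{X_K'}\le(M/K)^{1/4}\|h\|_{X_M'}\qquad(K\le M),\nonumber\\
 \|(g^2+W)\phi\|_{X_K'}\le\big(K^{-1/2}[g]^2+\|W\|_2\big)\|\phi\|_{X_K}.\label{mult}
\end{gather}

\begin{lemma}\label{linear}
Let $\Theta$ be cancellative of scale $K$, let $h\in L^{4/3}$, and let $U$ be a free wave.
\begin{itemize}
\item[(a)] $\|\Theta Gh\|_{X_K}+\|(1-S_K)Gh\|_{X_K}\lesssim\|h\|_{X_K'}$.
\item[(b)] $\|\Theta U\|_{X_K}\lesssim K^{-1/2}\En(U)^{1/2}$.
\item[(c)] In (E), if $h$ has spatial frequency $\lesssim K$, then $\|\int_Ie^{\pm it|D|}h(t)\,dt\|_{L^2}\lesssim K^{1/2}\|h\|_{X_K'}$ for every interval $I$.
\end{itemize}
\end{lemma}

\begin{proof}
For $g\ge0$ let $[g]_K^4$ be the supremum of the cone integrals of $g^4$, averaged over the vertex against $|\theta_K|$ and its reflection. Then $[\cdot]_K$ is subadditive, and $[g]_K^4\lesssim\min\{[g]^4,K\|g\|_4^4\}$. We claim that
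\begin{equation}\label{stein}
 \|g\,\Theta G\,g\|_{L^2\to L^2}\lesssim K^{-1/2}[g]_K^2 .
\end{equation}
We may take $g$ simple and compactly supported. Let $G_\zeta$ be convolution in time with $t_+^\zeta\sin(t\omega)/\omega$, where $\omega=\mathcal L^{1/2}$. Consider the analytic family
\[
 T_\zeta=(\zeta+1)e^{\zeta^2}g^{1+\zeta}\,\Theta G_\zeta\,g^{1+\zeta},\qquad|\operatorname{Re}\zeta|\le1 .
\]
If $\operatorname{Re}\zeta=1$, the kernel of $G_\zeta$ is bounded by $\delta(t-t'-d)$. Schur's test with the test function $g^2$ gives $\|T_\zeta\|\lesssim[g]_K^4$. If $\zeta=-1+i\gamma$, the symbol of $(\zeta+1)G_\zeta$ is
\[
 \frac{\Gamma(1+i\gamma)}{2i\omega}\Big[(0+i(\lambda-\omega))^{-i\gamma}-(0+i(\lambda+\omega))^{-i\gamma}\Big]=O\Big(\frac{e^{C|\gamma|}}{|\lambda|+\omega}\Big).
\]
The symbol of $\Theta$ is $O((|\lambda|+\omega)/K)$, so $\|T_\zeta\|\lesssim K^{-1}$. Stein's interpolation theorem gives \eqref{stein}.

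An \emph{atom of the first kind} is a function $K^{1/4}gk$ with $[g]\le1$ and $\|k\|_2\le1$. An \emph{atom of the second kind} is a function $h$ with $\|h\|_{4/3}\le1$. Taking $g=K^{-1/4}|h|^{1/3}$ in the second case, we see that every atom has the form $K^{1/4}gk$ with $[g]_K\lesssim1$ and $\|k\|_2\le1$. By \eqref{stein} with $g=g_1+g_2$, we have $|\langle\Theta Gh_1,h_2\rangle|\lesssim1$ for any two atoms.

The same bound holds for $1-S_K=\sum_{M>K}\Delta_M$. If one of the atoms is of the first kind, the term $M$ gains a factor $(K/M)^{1/4}$. If both are of the second kind, use $G:L^{4/3}\to L^4$.

The norm of $X_K$ is comparable to the supremum of the pairings with atoms. So the adjoints of the two operators map atoms boundedly into $X_K$, and (a) follows by duality.

For (b), the $TT^*$ operator is $\Theta\Theta^*\omega^{-2}\cos((t-t')\omega)$. On free waves $\Theta\Theta^*=K^{-1}\partial_t\Theta'$ with $\Theta'$ cancellative. Hence $TT^*=-K^{-1}\Theta'(G-G^*)$, and the bound for atoms applies.

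By duality, (b) bounds the part of the integral in (c) with $|\xi|\sim M\lesssim K$ by $M^{1/2}\|h\|_{X_M'}\lesssim M^{1/4}K^{1/4}\|h\|_{X_K'}$. Summing over $M$ gives (c).
\end{proof}

\section{Interaction Morawetz Estimates and a Space-time Bound}

In this section $3<p<5$, the setting is (E), and $\Box v+F(v)=f$. A \emph{majorant} is a measurable function $z\ge0$ with
\begin{equation}\label{major}
 z\ge G|f|\quad\hbox{if }p\le4,\qquad\qquad z\ge G(|f|+2^pz^p)\quad\hbox{if }p>4 .
\end{equation}
We write $y=(|v|-z)_+$.

\begin{proposition}\label{count}
Let $v\in C(\Rm;H^1)\cap C^1(\Rm;L^2)$ be bounded, let $f$ be continuous, and let $z$ be a majorant. Assume that
\[
 \sup_tE(v[t])+\iint|f||\partial v|\le\cE\le1,\qquad\iint|fv|\le B .
\]
If $\Omega$ is a union of $n$ unit cubes in $\Rm^4$ and $\eta>0$, then $\iint_\Omega y^{p+3}\lesssim_{\eta,B}n^\eta\cE^2$.
\end{proposition}

\subsection{Localization and Small Cubes}

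We call $v$ \emph{$(\cE,B)$-admissible} if $v\in C^2$, $f\in C_c^\infty$, $v$ is supported in $\{|x|\le|t|+R_0\}$ for some $R_0$, and
\[
 \sup_tE(v[t])+\iint|f||\partial v|\le\cE,\qquad\iint|fv|\le B\cE^{1-1/\nu}.
\]
When lengths are multiplied by $L$, the scaling symmetry multiplies $\cE$ by $L^{-\nu}$ and $\iint y^{p+3}$ by $L^{-2\nu}$. It leaves $B$ unchanged. The energy identity gives, for every bounded $1$-Lipschitz function $\vartheta$,
\begin{equation}\label{flux}
 \int_{\Rm^3}\Big(\big|\nabla[v(\vartheta(x),x)]\big|^2+|v(\vartheta(x),x)|^{p+1}\Big)dx\lesssim\cE .
\end{equation}

\paragraph{Localization} Let $\mathcal D$ be a truncated backward light cone with base at time $t_1$. Let $\chi\in C_c^\infty(\Rm^3)$ equal $1$ on the base. The solution $v'$ with data $\chi v[t_1]$ and force $f1_{\mathcal D}$ equals $v$ on $\mathcal D$.

Approximate these data in $H^1\times L^2$ by $C_c^\infty$ data. Approximate the force in $L^2$ by $f_j\in C_c^\infty$ with $|f_j|\le|f|1_{\mathcal D}$. The solutions $v_j$ are admissible, and $z$ is still a majorant for them. They converge to $v'$ in $H^1\times L^2$, locally uniformly in time, and the integrals of $|f_j||\partial v_j|$ and $|f_jv_j|$ converge. By Fatou's lemma, estimates for admissible solutions pass to $v'$.

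Taking $\mathcal D$ and $\chi$ large, we see that it suffices to prove Proposition \ref{count} for admissible solutions. We also see that the bound \eqref{flux} on $|v|^{p+1}$ holds under its hypotheses.

\begin{lemma}\label{small}
If $v$ is admissible, $\cE$ is sufficiently small and $Q$ is a unit cube, then $\iint_Qy^{p+3}\lesssim\cE^2$.
\end{lemma}

\begin{proof}
Work in the slab $t_0\le t\le t_0+1$ which contains $Q$. Let $v_L$ be the free wave with data $v[t_0]$. By \eqref{str}, its $L^8$ and $L^pL^{2p}$ norms in the slab are $O(\cE^{1/2})$.

Let $p\le4$. Then $y\le|v_L|+G(1_{t>t_0}|v|^p)$. Let $\tilde v$ be the restriction of $v$ to a backward cone, continued along $t=t_0$. By \eqref{flux} and the inequalities of Hardy and Sobolev, $\int\tilde v^4/|x-x'|\,dx'\lesssim\cE^2$. H\"older's inequality now bounds the Duhamel term pointwise by $C\cE^{p/2}$.

Let $p>4$. Then \eqref{major} gives $y\le|v_L|+2^pG(1_{t>t_0}y^p)$. By \eqref{str} with $\sigma=1$ and a continuity argument in $L^pL^{2p}$, we get $\|y\|_8\lesssim\cE^{1/2}$ in the slab.

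In both cases $\|y\|_{L^8(Q)}\lesssim\cE^{1/2}$, and $4<p+3<8$.
\end{proof}

\subsection{The Interaction Morawetz Estimate}

Put $\Lambda=\frac12(v_t^2-|\nabla v|^2)-\frac{|v|^{p+1}}{p+1}$ and
\[
 e=v_t^2-\Lambda,\qquad j=-v_t\nabla v,\qquad\sigma=\nabla v\otimes\nabla v+\Lambda I .
\]
Then $\partial_te+\nabla\cdot j=fv_t$ and $\partial_tj+\nabla\cdot\sigma=-f\nabla v$. Moreover $e-|j|\ge|v|^{p+1}/(p+1)$.

Fix a smooth probability density $\mu=\mu_0^4$, where $\mu_0$ is smooth and supported in the unit ball of $\Rm^4$. For a scale $\ell$ write $\tilde h(t,x)=\int h(t+\ell\tau,x+\ell\xi)\mu(\tau,\xi)\,d\tau d\xi$. Put
\[
 \mathcal B(t,x,x')=\tilde e(t,x)\tilde e(t,x')-\tilde j(t,x)\cdot\tilde j(t,x')\ge0,\qquad c=\nu/20 .
\]

\begin{lemma}\label{mor}
Let $v$ be $(1,B)$-admissible. Let $D$ be large, and let $J$ be a union of $n$ intervals of length $3D$. With $\ell=D^{1-2c}$ and $L=D^{1-c}$ we have
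\[
 \frac1L\int_J\iint_{|x-x'|\le12L}\mathcal B\,dx\,dx'\,dt\lesssim_B1+nD^{-c}.
\]
\end{lemma}

\begin{proof}
We let the scales depend on time. Put $\varrho(t)=D+\operatorname{dist}(t,J)$, $\ell=\varrho^{1-2c}$ and $L=\varrho^{1-c}$.

\paragraph{Step 1: positivity} The equation gives
\[
 \Lambda-\frac{|v|^{p+1}}{p+1}=\frac14\Box(v^2)+\frac{p-3}{2(p+1)}|v|^{p+1}-\frac12fv .
\]
Since $|\Box\mu|\lesssim\mu^{1/2}$, the mollification of $\Box(v^2)$ is $O\big(\ell^{-2}(\widetilde{|v|^{p+1}})^{2/(p+1)}\big)$. Let $\mathfrak n$ be the negative part of the mollified left hand side. By Young's inequality, and since also $\mathfrak n\lesssim\tilde e$,
\begin{equation}\label{neg}
 \mathfrak n\lesssim\min\{\ell^{-3-\nu},\tilde e\}+\widetilde{|fv|}.
\end{equation}
For $(\alpha,\gamma)\in\Rm\times\Rm^3$ we have
\[
 \alpha^2e+2\alpha\gamma\cdot j+\sigma(\gamma,\gamma)=(\alpha v_t-\gamma\cdot\nabla v)^2+(|\gamma|^2-\alpha^2)\Lambda .
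\]
This is nonnegative if $|\gamma|\le|\alpha|$. If $|\gamma|>|\alpha|$, its mollification is at least $-|\gamma|^2\mathfrak n$. Hence $\hat\sigma=\tilde\sigma+\mathfrak nI$ satisfies $\hat\sigma\ge0$ and $\tilde e\hat\sigma\ge\tilde j\otimes\tilde j$. Also $\operatorname{tr}\sigma-e=2(\Lambda-\frac{|v|^{p+1}}{p+1})$, so $\operatorname{tr}\hat\sigma\ge\tilde e$. With primes denoting values at $x'$, we conclude that
\[
 A=\tfrac12\big(\tilde e'\hat\sigma+\tilde e\hat\sigma'-\tilde j\otimes\tilde j'-\tilde j'\otimes\tilde j\big)\ge0,\qquad\operatorname{tr}A\ge\mathcal B .
\]

\paragraph{Step 2: monotonicity} Let $a=(L^2+|x-x'|^2)^{1/2}$, so that $L^2a^{-3}I\le\nabla_x^2a\le a^{-1}I$. Define
\[
 \mathcal M(t)=\iint\tilde e'\,\tilde j\cdot\nabla_xa\,dx\,dx',\qquad|\mathcal M|\le1 .
\]
Differentiating the mollifier, we find that $\tilde e$ and $\tilde j$ satisfy the two conservation laws with additional fluxes $O(|\dot\ell|\tilde e)$ and with sources $O(\widetilde{|f||\partial v|})$. Therefore
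\begin{align*}
 \mathcal M'\ge{}&\iint\frac{L^2}{a^3}\mathcal B-C\iint\frac{\tilde e'\mathfrak n}a-C\frac{|\dot\ell|}L-C\int\widetilde{|f||\partial v|}\,dx\\
 &-\frac{L|\dot L|}2\iint\frac{|x-x'|}{a^3}\,|\tilde e'\tilde j-\tilde e\tilde j'| .
\end{align*}
Since $|\tilde e'\tilde j-\tilde e\tilde j'|^2\le2\tilde e\tilde e'\mathcal B$, the last term is at most half of the first plus $C\dot L^2/L$. By \eqref{neg} and the inequality $\int|h|/|x-x'|\,dx\lesssim\|h\|_{L^1}^{2/3}\|h\|_{L^\infty}^{1/3}$, the second term is $O(\ell^{-1-\nu/3}+\int\widetilde{|fv|}\,dx)$.

Each of $|\dot\ell|/L$, $\dot L^2/L$ and $\ell^{-1-\nu/3}$ is at most $\varrho^{-1-c}$, and $\int\varrho^{-1-c}dt\lesssim nD^{-c}$. The terms containing $f$ integrate to $O(1+B)$, because $|\dot\ell|\le1/2$. Integrating in time proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{count}}

Call an exponent $\gamma>0$ \emph{good} if, for every $B$, all $(\cE,B)$-admissible solutions and all cubes $Q$ of side $R$ satisfy
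\[
 \iint_Qy^{p+3}\lesssim_{\gamma,B}(1+R\cE^{1/\nu})^\gamma\cE^2 .
\]
By Lemma \ref{small} and scaling, $\gamma=4$ is good. Let $\gamma$ be good, let $\cE=1$, and let $\Omega$ be a union of $n$ cubes of large side $D$. We shall prove that
\begin{equation}\label{onestep}
 \iint_\Omega y^{p+3}\lesssim_{\gamma,B}D^{(1-c)\gamma}(1+nD^{-c}).
\end{equation}
The case $n=1$ shows that $(1-c)\gamma$ is good, so every positive exponent is good. The proposition then follows by scaling to $\cE=1$ and choosing $D\sim n^{1/c}$.

Let $\Omega^*$ be the union of the tripled cubes, and let $J$ be its projection to the time axis. Take $\ell$ and $L$ from Lemma \ref{mor}. For $(t_0,x_0)\in\Omega^*$ put
\[
 Q=[t_0+L,t_0+2L]\times B(x_0,L),\qquad(E_*,P_*)=\int_{B(x_0,6L)}(\tilde e,\tilde j)(t_0)\,dx .
\]
Write $P_*=|P_*|\omega$ with $|\omega|=1$, and put $m_*=E_*-|P_*|$. Then $E_*m_*\le\iint_{B(x_0,6L)^2}\mathcal B$.

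By Markov's inequality there is a time $t_1$ with $|t_1-t_0|\le\ell$ at which
\[
 \int_{B(x_0,5L)}e\le3E_*,\qquad\int_{B(x_0,5L)}(e-\omega\cdot j)\le3m_* .
\]
Localize at time $t_1$, using the smallest truncated cone $\mathcal D$ which contains $Q$. Use a cut-off of scale $L$, equal to $1$ on $B(x_0,4L)$ and supported in $B(x_0,5L)$. The cut-off costs
\[
 L^{-2}\int_{B(x_0,5L)}v^2\lesssim\int_{B(x_0,5L)}|v|^{p+1}+L^{-\nu}\lesssim m_*+L^{-\nu}.
\]
Put $\mu_Q=\iint_{\mathcal D}|f||\partial v|$ and
\[
 \mathsf a=E_*+L^{-\nu}+\mu_Q\lesssim1,\qquad\mathsf b=m_*+L^{-\nu}+\mu_Q\le\mathsf a .
\]
For $t\le t_1$ the localized solution is unforced. Its energy $E'$ and momentum $P'$ satisfy $E'+\omega\cdot P'\lesssim\mathsf a$ and $E'-\omega\cdot P'\lesssim\mathsf b$.

Apply the Lorentz boost in the direction $\omega$ which multiplies these two numbers by $\Gamma^{-1}$ and $\Gamma$ respectively, where $\Gamma=(\mathsf a/\mathsf b)^{1/2}$. The boost preserves the equation, the operator $G$, and the integrals of $y^{p+3}$ and $|fv|$. It increases $\iint|f||\partial v|$ by at most a factor $C\Gamma$.

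The boosted approximating solutions are therefore $(\cE',B')$-admissible with $\cE'=C\sqrt{\mathsf{ab}}\lesssim1/\Gamma$. Here $B'$ depends only on $B$, since $\cE'\lesssim1$ and $\nu<1$. The image of $Q$ lies in a cube of side $C\Gamma L$, and $\Gamma L(\cE')^{1/\nu}\lesssim L$. As $\gamma$ is good,
\[
 \iint_Qy^{p+3}\lesssim L^\gamma\mathsf{ab}\lesssim L^\gamma\big(E_*m_*+L^{-\nu}E_*+L^{-2\nu}+\mu_Q\big).
\]
Integrate this over $\Omega^*$ against $L^{-4}dt_0dx_0$. The left hand side then controls $\iint_\Omega y^{p+3}$. By Lemma \ref{mor}, the first term in the bracket contributes $O(1+nD^{-c})$. The other three contribute $O(nDL^{-1-\nu})$, $O(nD^4L^{-4-2\nu})$ and $O(1)$. This proves \eqref{onestep}.\qed

\section{Low Frequency Estimates}

Fix a nondecreasing function $\mathsf m$ which is smooth on $(0,\infty)$, equals $x^{p-3}$ on $[0,1]$, and is constant on $[2,\infty)$. Put $m(\phi)=\mathsf m(|\phi|)$ in (E) and $m(\phi)=\mathsf m(e^{-t}|\phi|)$ in (H). Define
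\[
 \cF(\phi)=m(\phi)\phi^3,\qquad\cP(\phi)=m(\phi)\phi^4,\qquad\cQ(\phi)=m(\phi)^{1+\beta}\phi^4 .
\]
In (E), if $|\phi|\le1$, these equal $F(\phi)$, $|\phi|^{p+1}$ and $|\phi|^b$. In both settings $\cF\in C^3$, and
\begin{equation}\label{der}
 |\partial_t^i\partial_\phi^k\cF|\lesssim m(\phi)|\phi|^{3-k}\qquad(i+k\le3).
\end{equation}

Let $\uin$ be a free wave, and suppose that
\[
 u=\uin-G(\cF(\bar u)+H)\in L^4,\qquad\bar u=S_Nu,\qquad H\in L^{4/3}.
\]
We assume, for a sufficiently small $\eps$, that
\begin{equation}\label{hyp}
 [\cP(S_{2N}u)^{1/4}]^4+\En(S_{2N}\uin)\lesssim\eps N,\qquad\iint\cQ(S_{2N}u)+\|H\|_{X_N'}\lesssim\eps .
\end{equation}
In (H) we also assume that $N\ge2$ and $\iint\cP(S_{2N}u)\lesssim\eps N$.

An \emph{average} is the convolution of $S_{2N}u$ with a measure of bounded mass. In (H) we require this measure, and all translations below, to lie in a fixed bounded interval. Examples of averages are the translates of $K^{-|\alpha|}Z^\alpha S_Ku$ with $K\le N$.

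The functions $\cP$ and $\cQ$ are doubling and comparable to convex functions of $\phi$. They change by bounded factors under the allowed translations. By Jensen's inequality, the assumed bounds on $\cP$ and $\cQ$ hold for every average. They also hold for the maximum $\phi_*$ of the moduli of finitely many averages.

From now on $g$ denotes any function with $[g]^4\lesssim\eps N$. For instance $m(\phi_*)\phi_*^k\lesssim g^k$ for $k=2,3,4$, with $g=\cP(\phi_*)^{1/4}$.

A \emph{third order term at scale $K$} is a product $m(\phi_0)|\phi_1\phi_2\phi_3|$ of the following form. The function $\phi_0$ is an average, and $\phi_i$ is a translate of $Z^{\alpha_i}S_Ku$ for $i=1,2,3$. We require $\sum|\alpha_i|=3$ in (E), and $\sum|\alpha_i|\le3$ in (H). By \eqref{der}, $|Z^3\cF(S_Ku)|$ is bounded by finitely many such terms.

\begin{proposition}\label{low}
Under these assumptions, for $K\le N$, every third order term $h$ at scale $K$ satisfies
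\begin{equation}\label{third}
 \|h\|_{\cK'}\lesssim\eps^{3/4}K^{13/4}(N/K)^{\beta/2}.
\end{equation}
Moreover
\begin{equation}\label{yK}
 y_K:=\max_{|\alpha|\le4}K^{-|\alpha|}\|Z^\alpha\Delta_Ku\|_{X_K}\lesssim\eps^{1/2}(N/K)^{\beta/2}.
\end{equation}
In (H) we also have $\|Z^4\bar u\|_\cK\lesssim\eps^{1/2}N^{15/4}$.
\end{proposition}

\begin{proof}
Put $Y=\sup_{K\le N}(K/N)^{\beta/2}y_K$. This is finite by Lemma \ref{linear}, since the source lies in $L^{4/3}$.

Let $\psi$ be one of the averages which define $\phi_*$, and let $M\le N$. With $g=\cP(\phi_*)^{1/4}$ we have
\[
 \|m(\phi_*)\phi_*^2\psi\|_{\cK'}\le[g]\,\|m(\phi_*)^{1/2}g\psi\|_2 .
\]
Where $m(\phi_*)\le M/N$, the last norm is at most $(M/N)^{1/2}[g]\|\psi\|_\cK$. On the complement, its square is at most $(N/M)^{\beta-1/2}\iint\cQ(\phi_*)$. Hence
\begin{equation}\label{basic}
 \|m(\phi_*)\phi_*^2\psi\|_{\cK'}\lesssim\eps^{1/2}M^{1/2}\|\psi\|_\cK+\eps^{3/4}M^{1/4}(N/M)^{\beta/2}.
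\end{equation}

In a third order term, write the product of the differentiated factors as a telescoping sum over $M\le K$, replacing $S_K$ by $S_M$. The $M$-th summand is bounded by finitely many expressions $CM^3m(\phi_*)\phi_*^2|\psi|$, where $\psi$ is a translate of $M^{-|\alpha|}Z^\alpha\Delta_Mu$. In particular $\|\psi\|_\cK\le M^{-1/4}y_M$.

In (H) there remain the terms with $M=1$ and those with no derivative. Their $\cK'$ norm is at most $C[g](\iint\cP(\phi_*))^{1/2}\lesssim(\eps N)^{3/4}\le\eps^{3/4}N^{\beta/2}$.

Since $\beta<13/2$, summing \eqref{basic} gives
\begin{align}
 \|h\|_{\cK'}&\lesssim(\eps^{1/2}Y+\eps^{3/4})\sum_{M\le K}M^{13/4}(N/M)^{\beta/2}\nonumber\\
 &\lesssim(\eps^{1/2}Y+\eps^{3/4})K^{13/4}(N/K)^{\beta/2}.\label{third2}
\end{align}
Next apply \eqref{basic} with $M=K$ and $\psi=\bar u-S_Ku=\sum_{K<M\le N}\Delta_Mu$. This gives
\[
 \|\cF(\bar u)-\cF(S_Ku)\|_{\cK'}\lesssim(\eps^{1/2}Y+\eps^{3/4})K^{1/4}(N/K)^{\beta/2}.
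\]
Split the source as $\cF(S_Ku)+(\cF(\bar u)-\cF(S_Ku))+H$. Use \eqref{moments} with $j=3$ on the first part, and apply Lemma \ref{linear}:
\[
 y_K\lesssim(\eps N/K)^{1/2}+(\eps^{1/2}Y+\eps^{3/4})(N/K)^{\beta/2}+\eps(N/K)^{1/4}.
\]
Thus $Y\lesssim\eps^{1/2}+\eps^{1/2}Y$. This proves \eqref{yK}, and \eqref{third} follows from \eqref{third2}.

In (H) the operator $Z^4S_1$ is cancellative, and $\|\cF(\bar u)\|_{\cK'}\lesssim(\eps N)^{3/4}$. So Lemma \ref{linear} gives $\|Z^4S_1u\|_\cK\lesssim\eps^{1/2}N^{3/4}$. Adding $\sum_{2\le K\le N}K^{15/4}y_K$ proves the last claim.
\end{proof}

\section{Application on Global Existence and Scattering}

\subsection{Proof of Theorem \ref{main1}}

We work in (E), and put $b_K=K^{s-1/2}\|\Delta_Ku\|_{X_K}$.

\begin{proposition}\label{uniform}
Let $\eps$ be sufficiently small. Let $u$ be a regular solution with
\begin{equation}\label{data}
 \|(1-S^x_{2^{-10}})u[0]\|_{\cH^s}\le\eps,\qquad E(S_N^xu[0])\le\eps^2N^\nu\quad(N\ge1).
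\end{equation}
Then
\begin{equation}\label{P}
 \sup_tE(S_2u[t])+\big[|S_2u|^{(p+1)/4}\big]^4+\iint|S_2u|^b\le\eps,\qquad\sum_{K>1}b_K^2\le\eps^{4/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $u^{[N]}=N^{-2/(p-1)}u(\cdot/N)$. For $N\ge1$ this solution again satisfies \eqref{data}. Write $u=\uin-GF(u)$, where $\uin$ is a free wave of finite energy.

For large $N$, the solution $u^{[N]}$ satisfies \eqref{P}. Indeed, its energy, its flux and its $L^b$ norm tend to zero, and Lemma \ref{linear} gives $b_K\le C_uK^{s-1}$ for $u$. By downward induction on $N=64^j$, it suffices to prove the following: if $u$ satisfies \eqref{data} and \eqref{P}, then $u^{[1/64]}$ satisfies \eqref{P}.

Put $\bar u=S_1u$, $w=u-\bar u$ and $H=F(u)-F(\bar u)$. By Bernstein's inequality, every average is bounded by $C\eps^{1/2}<1$. Hence $\phi_*^{p-1}\lesssim g^2$. The embedding $\dot B^{s-1/2}_{4,2}(\Rm^4)\subset L^r$ and \eqref{mult} give
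\begin{equation}\label{wsmall}
 \|w\|_{X_1}+\|w\|_r\lesssim\eps^{2/3},\qquad\|H\|_{X_1'}\lesssim\eps^{7/6}.
\end{equation}
Letting $t\to-\infty$ shows that $\En(S_2\uin)\lesssim\eps$. So Proposition \ref{low} applies with $N=1$. Every third order term at scale $1$ therefore has $\cK'$ norm $O(\eps^{3/4})$.

\paragraph{Step 1: high frequencies} Let $\delta_a$ denote the difference with step $a\in\Rm^4$. Let $w_*=\max(|w|,|w(\cdot+a)|)$. The mean value theorem gives
\[
 |\delta_aH|\lesssim(g^2+w_*^{p-1})\big(|\delta_aw|+\min(1,|a|)w_*\big).
\]
By \eqref{mult},
\[
 \|\delta_aH\|_{X_1'}\lesssim\eps^{1/2}\sum_{M>1}\min(1,M|a|)M^{1/2-s}b_M .
\]
Let $K>1/64$. Let $\Theta$ be either a cancellative operator of scale $K$, or a spatial projection $P_K$ to $|\xi|\sim K$. In both cases its kernel has mean zero, so
\[
 \|\Theta F(u)\|_{X_K'}\lesssim K^{-3}\eps^{3/4}+\eps^{1/2}\sum_{M>1}\min(1,M/K)M^{1/2-s}b_M .
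\]
The data of $\uin$ differ from $u[0]$ by the Duhamel integral over $t<0$. We estimate its projection $P_K$ by Lemma \ref{linear}(c). Then parts (a) and (b) of that lemma give
\[
 b_K\lesssim\|P_Ku[0]\|_{\cH^s}+K^{-2}\eps^{3/4}+\eps^{1/2}\sum_{M>1}\min(1,M/K)(K/M)^{s-1/2}b_M .
\]
Since $0<s-\frac12<1$, Schur's test yields
\begin{equation}\label{hi}
 \sum_{K>1/64}b_K^2\lesssim\eps^{3/2}.
\end{equation}

\paragraph{Step 2: an approximate solution} We have $\Box\bar u+F(\bar u)=\bar f$, where $\bar f=(1-S_1)F(\bar u)-S_1H$. We do not control $\iint|\bar f||\partial\bar u|$, so we first correct $\bar u$ at high frequency.

Let $V=F'(\bar u)$, $\kappa_k=2^{-k-5}$ and $V_k=S_{\kappa_k}V$. Define
\[
 h_0=-(1-S_{1/4})\bar f,\qquad\phi_k=Gh_k,\qquad h_{k+1}=-V_k\phi_k\qquad(k\ge0).
\]
All these functions have frequency at least $\frac14-\sum2\kappa_k=\frac18$. For $|\alpha|\le2$ we have $\|Z^\alpha\bar f\|_{X_1'}\lesssim\eps^{3/4}$, by \eqref{third} and \eqref{wsmall}. Also $|Z^\alpha V|+|Z^\alpha V_k|\le g^2$, with $[g]^4\lesssim\eps$ uniformly in $k$. Lemma \ref{linear}(a) and \eqref{mult} give
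\begin{equation}\label{dyson}
 \sum_{|\alpha|\le2}\big(\|Z^\alpha h_k\|_{X_1'}+\|Z^\alpha\phi_k\|_{X_1}\big)\lesssim(C\eps^{1/2})^k\eps^{3/4}.
\end{equation}
Put $\phi=\sum\phi_k$ and $v=\bar u+\phi$. Since $W^{2,4}(\Rm^4)\subset C^{1/2}$, the function $v$ has $C^{1/2}$ norm at most $1$. In particular $|v|\le1$.

Write $R(\psi)=F(\bar u+\psi)-F(\bar u)-V\psi$. Then $\Box v+F(v)=f$, where
\begin{equation}\label{force}
 f=-S_{1/4}\big(w\,(1-S_{1/8})V+R(w)\big)+\sum_k\phi_k(1-S_{\kappa_k})V+R(\phi).
\end{equation}
The first term equals $-S_{1/4}H$, because $S_{1/4}(w\,S_{1/8}V)=0$. The function $f$ is bounded, continuous and in $L^{4/3}$. We have $|R(\phi)|+|ZR(\phi)|\lesssim(g^2+\phi^2)(|\phi|+|Z\phi|)$, and therefore
\begin{equation}\label{fnorm}
 \|f\|_{X_1'}+\|Zf\|_{X_1'}\lesssim\eps^{7/6}.
\end{equation}

\paragraph{Step 3: the energy of $v$} Let $\psi_a=(|\bar u|+|Z\bar u|)(\cdot+a)$. We claim that, for $\kappa\le1$,
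\begin{equation}\label{comm}
 \|\psi_a\,(1-S_\kappa)V\|_{\cK'}\lesssim\kappa^{-3}\langle a\rangle\eps^{3/4}.
\end{equation}
By \eqref{moments} with $j=2$, the product of $(1-S_\kappa)V$ with a translate of $Z\bar u$ is bounded by $\kappa^{-2}$ times an integral of third order terms. As $\bar u(\cdot+a)-\bar u$ is an integral of such translates, it remains to treat $\bar u(1-S_\kappa)V$. Let $k$ be the kernel of $S_\kappa$. Then
\[
 \bar u(1-S_\kappa)V=p(1-S_\kappa)F(\bar u)-\int_0^1\!\!\int k(a')\,a'\cdot Z\bar u(\cdot-\theta a')\,V(\cdot-a')\,da'd\theta .
\]
For the first term use \eqref{moments} with $j=3$. In the second, the moments of $a'k(a')$ vanish. A second order Taylor expansion in $a'$ then leaves only third order terms, with total weight $O(\kappa^{-3})$. This proves \eqref{comm}.

Next, $\psi_a|R(w)|\lesssim g^2w^2+|w|^{p+1}$. Since $4\le p+1\le r$, the integral of this is $O(\eps^{11/6})$. The same bound holds with $\phi$ in place of $w$.

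Use these estimates in \eqref{force} for the contribution of $\bar u$. Use \eqref{dyson} and \eqref{fnorm} for that of $\phi$. We obtain
\begin{equation}\label{work}
 \iint|f|(|v|+|\partial v|)\lesssim\eps^{17/12}.
\end{equation}

For the initial energy, write $v=S_1^xu-W+\phi$, where
\[
 W=S_1^x(1-S_1^t)u=-GS_1^x(1-S_1^t)F(u).
\]
The source of $W$ has $X_1'$ norm $O(\eps^{3/4})$. By Lemma \ref{linear}(c) and \eqref{dyson},
\[
 \|\partial W\|_{L^\infty L^2}\lesssim\eps^{3/4},\qquad\|\partial\Delta_K\phi\|_{L^\infty L^2}\lesssim K^{-3/2}\eps^{3/4}.
\]
The space-time frequencies of $W$ and $\phi$ are bounded below, so these two functions are also $O(\eps^{3/4})$ in $L^\infty L^2$. Hence $E(v[0])\lesssim\eps^{3/2}$. By \eqref{work} and \eqref{flux},
\begin{equation}\label{en}
 \sup_tE(v[t])+\big[|v|^{(p+1)/4}\big]^4\lesssim\eps^{17/12}.
\end{equation}

\paragraph{Step 4: the $L^b$ norm of $v$} Let $z_0=G|f|$. Since $|Z|f||\le|Zf|$, \eqref{fnorm} and Lemma \ref{linear}(a) give
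\[
 \|\Delta_Kz_0\|_4\lesssim\eps\min(K^{-1/4},K^{-1}).
\]
By Bernstein's inequality, $\|z_0\|_{L^qL^{\tilde q}}\lesssim\eps$ whenever $q,\tilde q\ge4$ and $0<\frac1q+\frac3{\tilde q}<\frac34$. This includes $L^{p+3}$. If $p\le4$, take $z=z_0$.

If $p>4$, it also includes $\mathcal Y=L^{2p/(1+s)}L^{2p/(2-s)}$. By \eqref{str}, $\|G(z^p)\|_{\mathcal Y\cap L^r}\lesssim\|z\|_{\mathcal Y}^p$. Monotone iteration therefore solves $z=z_0+2^pG(z^p)$ with $\|z-z_0\|_r\lesssim\eps$.

In both cases $z$ is a majorant and $\iint\min(z,1)^{p+3}\lesssim\eps^2$. By Proposition \ref{count}, every union $\Omega$ of $n$ unit cubes satisfies
\[
 \iint_\Omega|v|^{p+3}\lesssim_\eta n^\eta\eps^2 .
\]
Let $0<A\le1$. By H\"older continuity, a unit lattice cube which meets $\{|v|>A\}$ contributes at least $cA^{p+11}$ to this integral. Taking $\eta=1/2$, we see that there are $O(A^{-2(p+11)})$ such cubes. It follows that
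\[
 \iint_{|v|>A}|v|^{p+3}\lesssim_\eta A^{-\eta}\eps^2\qquad\hbox{for every }\eta>0 .
\]
Since $b>p+3$, summing over dyadic $A$ gives $\iint|v|^b\lesssim\eps^2$.

Finally $S_{1/32}u=S_{1/32}v$. By the last estimate, \eqref{en} and \eqref{hi}, the solution $u^{[1/64]}$ satisfies \eqref{P} with right hand sides $C\eps^{17/12}$ and $C\eps^{3/2}$. For small $\eps$ this closes the induction.
\end{proof}

Now let $u[0]\in\cH^s$. As $N\to\infty$, we have
\[
 \|(1-S_N^x)u[0]\|_{\cH^s}\to0,\qquad N^{-\nu}\|S_N^xu[0]\|_{\cH^1}^2\to0 .
\]
Also $\|h\|_{L^{p+1}}^{p+1}\lesssim\|h\|_{\dot H^s}^{p-1}\|h\|_{\dot H^1}^2$. So, after a rescaling, \eqref{data} holds for all data in a neighbourhood of $u[0]$ in $\cH^s$.

Choose regular solutions $u_n$ with $u_n[0]\to u[0]$ in $\cH^s$. Proposition \ref{uniform} and \eqref{wsmall} give, uniformly in $n$,
\begin{equation}\label{out}
 \begin{gathered}
 |S_1u_n|\le\tfrac12,\qquad\sup_tE(S_1u_n[t])+\iint|S_1u_n|^b\lesssim\eps,\\
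 \|(1-S_1)u_n\|_{L^4\cap L^r}\lesssim\eps^{2/3}.
 \end{gathered}
\end{equation}
Since $r\ge p+1$, it follows that $\int_{-T}^T\int|u_n|^r\lesssim1+T$. By continuous dependence and Fatou's lemma, $u$ obeys the same bound within its lifespan. Hence $u$ is global.\qed

\subsection{Proof of Theorem \ref{main2}}

We keep the above normalization, and choose $u_n[0]\to u[0]$ in $\cH^s\cap\cH^{1/2}$. By Fatou's lemma and time reversal, it suffices to bound $\|u_n\|_{L^r(t>0)}$ uniformly in $n$. We drop the index $n$. On $\{|u|>1\}$ we have $|u|\le2|(1-S_1)u|$, so \eqref{out} gives
\begin{equation}\label{out2}
 \iint\cQ(u)+\iint_{|u|>1}|u|^r+\|F(u)1_{|u|>1}\|_{4/3}\lesssim\eps .
\end{equation}

\paragraph{Step 1: reduction to a cone} Smooth spatial cut-offs to $\{|x|\gtrsim R\}$ are uniformly bounded on $\cH^s$ and $\cH^{1/2}$, and they tend strongly to zero as $R\to\infty$. By the small data theory and finite speed of propagation, there is $R$, independent of $n$, such that
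\[
 \|u\|_r+\|F(u)\|_{4/3}\lesssim\eps\qquad\hbox{in }\{|x|>R+|t|\}.
\]
In the cone $\mathcal C=\{|x|<t+R\}$ we have $u=\uin-G(1_{\mathcal C}F(u))$. Here $\uin$ is the free wave
\[
 \uin=u_L+\int_\Rm\frac{\sin((t-t')|D|)}{|D|}\big(1_{\mathcal C\cap\{t'<0\}}-1_{\mathcal C^c\cap\{t'>0\}}\big)F(u)(t')\,dt',
\]
and $u_L$ is the free wave with data $u[0]$. We have used that a source outside $\mathcal C$ has no advanced effect inside $\mathcal C$.

The source in this formula is the sum of two parts. One has $L^{4/3}$ norm $O(\eps)$. The other is bounded by $1$ and supported in a fixed compact set. So the data of $\uin$ lie within $O(\eps)$ of a fixed compact subset of $\cH^{1/2}$. They therefore lie within $O(\eps)$ of a fixed finite set of $C_c^\infty$ data.

Move the vertex of $\mathcal C$ to the origin and pass to the setting (H), with time variable $\tau$. We keep the letters $u$ and $\uin$ for the transformed functions. Then
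\[
 u=\uin-G(\cF(u)+h),\qquad\|h\|_{4/3}\lesssim\eps,
\]
and $h$ is supported in $\{e^{-\tau}|u|\ge1\}$. The integrals of $\cP$ and $\cQ$ are unchanged by the transformation. The pointwise decay of regular solutions shows that $\cF(u)+h\in L^1L^2$ and $|u|\le C_u\min(e^\tau,1/\cosh\rho)$.

\paragraph{Step 2: the free wave} Let $U$ be a Minkowski free wave with data in $\cH^{1/2}$. We claim that in (H)
\begin{equation}\label{rad}
 \En(S_KU)\lesssim K\|U[0]\|_{\cH^{1/2}}^2\qquad(K\ge1).
\end{equation}
By density we may take $C_c^\infty$ data. Let $\mathcal R(q,\omega)$ be the limit of $|x|U$ along $t-|x|=q$, $x=|x|\omega$. This is the radiation field of Friedlander \cite{Fr}. It maps the energy isometrically to a multiple of $\|\partial_q\mathcal R\|_{L^2}^2$, and it intertwines translations in $t$ and $q$. Hence $\|\mathcal R\|_{L^2_\omega\dot H^{1/2}_q}\sim\|U[0]\|_{\cH^{1/2}}$.

Put $\mathcal R_*(\sigma,\omega)=\mathcal R(e^\sigma,\omega)$. The hyperbolic energy is
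\[
 \iint\Big(\Phi_\tau^2+\Phi_\rho^2+\frac{|\nabla_\omega\Phi|^2}{\sinh^2\rho}\Big)d\rho\,d\omega,\qquad\Phi=|x|U .
\]
It is conserved, and $\tau-\rho=\log(t-|x|)$. Letting $\tau\to\infty$ shows that it equals $2\|\partial_\sigma\mathcal R_*\|_{L^2}^2$. Since $S_K$ acts on $\mathcal R_*$ by convolution in $\sigma$,
\[
 \En(S_KU)\lesssim K\iiint\frac{|\mathcal R_*(\sigma,\omega)-\mathcal R_*(\sigma',\omega)|^2}{4\sinh^2((\sigma-\sigma')/2)}\,d\sigma\,d\sigma'\,d\omega .
\]
In the variables $q=e^\sigma$ and $q'=e^{\sigma'}$, this integral is part of the Gagliardo integral for $\dot H^{1/2}$. This proves \eqref{rad}.

Combine \eqref{rad} with Step 1, \eqref{str} and Lemma \ref{linear}(b). We find $N_0\ge1/\eps$, independent of $n$, such that
\begin{equation}\label{inc}
 \En(S_N\uin)\lesssim\eps^2N,\qquad\|(1-S_N)\uin\|_{X_N}\lesssim\eps\qquad(N\ge N_0).
\end{equation}

\paragraph{Step 3: the induction} Consider the statement
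\begin{equation}\label{B}
 [\cP(S_{2N}u)^{1/4}]^4+\iint\cP(S_{2N}u)\le\eps N,\qquad\|(1-S_N)u\|_{X_N}\le\eps^{2/3}.
\end{equation}
It holds for all large $N$, depending on $n$. The first part follows from the pointwise bound and $u\in L^4$. The second follows from \eqref{inc}, Lemma \ref{linear}(a) and the density of $C_c^\infty$ in $L^{4/3}$.

We show that \eqref{B} for some $N\ge4N_0$ implies \eqref{B} for $N/4$. Put $v=S_Nu$, $w=u-v$ and $H=\cF(u)-\cF(v)+h$. Then $|H-h|\lesssim(g^2+w^2)|w|$, so $\|H\|_{X_N'}\lesssim\eps$. Thus Proposition \ref{low} applies.

By \eqref{inc}, \eqref{third} and Lemma \ref{linear}(a),
\[
 \|(1-S_{N/4})u\|_{X_{N/4}}\lesssim\eps+\sum_{K>N/4}K^{-13/4}\|Z^3\cF(v)\|_{\cK'}\lesssim\eps^{3/4}.
\]
This gives the second part of \eqref{B} for $N/4$.

For the first part, put $V=\partial_\phi\cF(v)$ and $R=\cF(u)-\cF(v)-Vw$. Then
\[
 \Box v+\cF(v)=f:=(1-S_N)\cF(v)-S_N(Vw)-S_N(R+h).
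\]
Let $\vartheta$ be a $1$-Lipschitz function on $\mathbb H^3$. Since $\mathcal L\ge0$, the linear energy flux through its graph is nonnegative. Therefore
\[
 \tfrac12\En(S_N\uin)+\iint_{\tau<\vartheta}\Box v\,Zv\ge0 .
\]
This is clear for compactly supported data and sources and bounded $\vartheta$. It extends by density, because $\Box v\in L^1L^2$.

Let $\mathcal G=\int_0^\phi\cF$. Then $\mathcal G\sim\cP$ and $\partial_\tau\mathcal G\le0$ at fixed $\phi$. Moreover $\cP\lesssim|\partial_\tau\mathcal G|+\cQ$. Integrating $\cF(v)Zv$ in $\tau$, we obtain
\begin{equation}\label{henergy}
 \int_{\mathbb H^3}\mathcal G(v)\big|_{\tau=\vartheta}+\iint_{\tau<\vartheta}|\partial_\tau\mathcal G|(v)\le C\eps^2N+\iint_{\tau<\vartheta}f\,Zv .
\end{equation}
We use this in two ways. First we let $\vartheta\to\infty$. Second, we take a cone $\vartheta=\tau_0\pm d$ and average \eqref{henergy} over $\tau_0$. For this we use a smooth probability density of scale $1/N$ which dominates a constant multiple of the kernel of $\hat\varphi(2\lambda/N)$.

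In both cases the last term becomes $\iint\chi f\,Zv$, where $|Z^k\chi|\lesssim N^k$. The function $Z\chi$ is supported in a layer $\Lambda=\{|\tau-\vartheta|\lesssim1/N\}$, which is empty in the first case. Note that $\|g\|_{L^4(\Lambda)}^4\lesssim\eps$. In Step 4 we prove that
\begin{equation}\label{err}
 \Big|\iint\chi f\,Zv\Big|\lesssim\eps^{21/20}N .
\end{equation}
Since $S_{N/2}u=\hat\varphi(2\lambda/N)v$, Jensen's inequality then gives
\[
 [\cP(S_{N/2}u)^{1/4}]^4+\iint\cP(S_{N/2}u)\lesssim\eps^{21/20}N .
\]
This is the first part of \eqref{B} for $N/4$.

\paragraph{Step 4: proof of \eqref{err}} We treat the three terms of $f$ in turn. Write $1-S_N=N^{-6}Z^6Q$, as in \eqref{moments}.

\emph{The term $(1-S_N)\cF(v)$.} After three integrations by parts, its contribution is
\[
 -N^{-6}\iint QZ^3\cF(v)\cdot Z^3(\chi Zv).
\]
If no derivative falls on $\chi$, Proposition \ref{low} bounds this by
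\[
 CN^{-6}\cdot\eps^{3/4}N^{13/4}\cdot\eps^{1/2}N^{15/4}=C\eps^{5/4}N .
\]
The other terms are bounded by integrals of expressions $N\iint_\Lambda m(\phi_*)\phi_*^3|\psi|$, with $\psi=N^{-k}Z^kv$ and $1\le k\le3$. Choose $M\sim\eps^{1/20}N$ and split $v=S_Mu+(v-S_Mu)$.

The first part of $\psi$ is at most $M/N$ times the modulus of an average. So it contributes $O(N\eps^{21/20})$. By \eqref{yK}, the second part contributes at most
\[
 CN\|g\|_{L^4(\Lambda)}^2[g]\sum_{M<K\le N}K^{-1/4}y_K\lesssim N\eps^{5/4}(N/M)^{7/2}\lesssim N\eps^{43/40}.
\]

\emph{The term $S_N(Vw)$.} Write $w=N^{-2}Z^2w'$, where $w'=N^{-4}Z^4Q(v+w)$. The operator $N^{-4}Z^4Q$ is convolution with a measure of bounded mass. Hence
\[
 \|w'\|_\cK\lesssim N^{-4}\|Z^4v\|_\cK+\|w\|_\cK\lesssim\eps^{1/2}N^{-1/4}.
\]
Up to sign, the contribution is
\[
 N^{-2}\iint w'\,Z^2\big(V\,S_N(\chi Zv)\big).
\]
If no derivative falls on $\chi$, the second factor is bounded by an integral of third order terms. Then \eqref{third} gives $O(\eps^{5/4}N)$. The other terms are bounded by integrals of expressions
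\[
 N\iint_\Lambda g^3|w'|\le N\|g\|_{L^4(\Lambda)}^2[g]\,\|w'\|_\cK\lesssim\eps^{5/4}N ,
\]
where the layer has been enlarged by a constant factor.

\emph{The term $S_N(R+h)$.} It suffices to bound $N\iint(|R|+|h|)|\psi|$, where $\psi$ is a translate of $Zv/N$. By \eqref{der}, $|R|\lesssim m(v)|v|w^2+m(w)|w|^3$. Hence $|R\psi|\lesssim g^2w^2+w^4$, and the integral of this is $O(\eps^{11/6})$.

On the support of $h$ we have $m(u)\ge1$, so there $\psi^4\lesssim\cQ(u)+\cQ(\psi)$. Therefore $\iint|h\psi|\lesssim\eps^{5/4}$. This proves \eqref{err}.

\paragraph{Step 5: conclusion} By induction, \eqref{B} holds for some $N\in[N_0,4N_0)$. Hence
\[
 \iint\cP(u)\lesssim\iint\cP(S_Nu)+\|(1-S_N)u\|_4^4\lesssim N_0 .
\]
Return to Minkowski space. Where $|u|\le1$ we have $|u|^r\le|u|^{p+1}=\cP(u)$. Together with \eqref{out2} and the exterior bound of Step 1, this gives
\[
 \int_0^\infty\!\!\int_{\Rm^3}|u|^r\,dx\,dt\lesssim N_0,
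\]
uniformly in $n$. The limiting solution obeys the same bound, and it scatters by the criterion of Section 2.1.\qed

\end{document}
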